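\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}\numberwithin{theorem}{section}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newenvironment{pf}{\par\medskip\noindent{\bf Proof.}\enspace}{\hfill Q.E.D.\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1.}\enspace}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\Oh}{\mathcal O}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\wS}{\widetilde S}
\newcommand{\wG}{\widetilde\Gamma}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
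\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}

\title{Mori flips of Type A and rigid quiver representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the 3-fold flips and divisorial contractions to curves that have
an elephant of Type~A, with no condition on the central fibre. The base of the
contraction determines an acyclic quiver and a dimension vector. A terminal
contraction exists if and only if this vector carries a rigid representation,
and the indecomposable summands then give its non-Gorenstein points. In
particular, a curve on an $A_{n-1}$ surface in a smooth 3-fold has a terminal
extraction if and only if $\GL(n)$ has a dense orbit on a certain product of
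Grassmannians.
\end{abstract}

\tableofcontents

\subsection*{Neighbourhoods of Type A}

Let $f\colon X\to Z\ni o$ be a projective bimeromorphic morphism from a
terminal 3-fold to a normal germ, with $-K_X$ ample and fibres of dimension
$\le1$. We call $f$ a {\em neighbourhood of Type~A} if there is a Du Val
surface $D\in|{-K_X}|$ whose image has a singularity of type $A$ at $o$. When
$f^{-1}(o)$ is irreducible, these are the semistable cases $k1A$ and $k2A$ of
Koll\'ar and Mori \cite{KM92}. They are the part of the problem of classifying
flips (\cite{CR}, Problem~5.3.1) for which Brown and Reid built their diptych
varieties \cite{BR1,BR2}.

Mori \cite{M02} treats $k2A$ by a division algorithm, and Mori and Prokhorov
\cite{MP} describe the hyperplane sections in case $k1A$. Hacking, Tevelev and
Urz\'ua \cite{HTU} construct the universal family when the central fibre is
irreducible and a nearby hyperplane section has $b_2=1$. Under these
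hypotheses they show that a terminal antiflip exists exactly when two axial
multiplicities satisfy $\al_1^2-\de\al_1\al_2+\al_2^2>0$. Extractions from
smooth curves are studied by Tziolas \cite{Tz} and by Chen, Chen and Chen
\cite{CCC}. For singular curves the central fibre is usually reducible. Ducat
\cite{D1,D2} treats curves on $A_1$ and $A_2$ surfaces in a smooth 3-fold and
extractions of low codimension, and leaves open the problem of an exact
condition for terminality.

\subsection*{Rigid quivers}

Theorem~\ref{th!main} gives such a condition for flips and extractions at
once. It allows any number of central curves, any singularities, and any
reduced curve $\Ga$ as the centre of the extraction. We attach to $Z$ and
$\Ga$ a quiver with a dimension vector $\bal$. Then $X$ is terminal if and
only if $\bal$ carries a rigid representation $M$. An indecomposable summand
of $M$ gives the index of a point of $X$, and its multiplicity contributes to
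the axial multiplicity there. The inequality of \cite{HTU} is the case of a
quiver with two vertices. Section~\ref{s!app} solves Ducat's problem in Type~A
and describes the $\G_m$ cover of every Type~A flip.

The Type~A elephant is a hypothesis throughout. We do not treat elephants of
type $D$ or $E$, or conic bundles.

\subsection*{Sources of the method}

The calculation in Section~\ref{s!two} is Mori's algorithm, in the cluster
algebra form of \cite{HTU}. Tevelev and Urz\'ua \cite{TU} relate antiflips of
general smoothings of cyclic quotient singularities to mutations of
exceptional collections and to acyclic quivers. The algebra in
Section~\ref{s!split} is the real root case of the algorithm of Derksen and
Weyman \cite{DW} for Kac's canonical decomposition. The count in
Section~\ref{s!crep} is in the spirit of Shokurov's difficulty, and
Section~\ref{s!def} runs a minimal model program in a family, as in
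\cite{KM92,dFH}. The new points are that the axial multiplicities form a
dimension vector whose rigidity is equivalent to terminality, and that
terminality depends only on numerical data.

\section{The classification}\label{s!class}

We work with complex analytic germs and shrink $Z$ freely. We use the minimal
model program for projective morphisms of analytic spaces \cite{F}, and the
standard results of \cite{KM98}. Discrepancies are written $a(F;X)$.

\subsection{Triples and their models}

A {\em triple} $(Z,S,\Ga)$ consists of
\begin{itemize}
\item a normal 3-fold germ $o\in Z$, smooth outside $o$;
\item a surface $S\cong(xy=u^n)$ through $o$ with $K_Z+S\sim0$;
\item a reduced curve $\Ga\subset S$, possibly empty.
\end{itemize}
We assume $n\ge2$. (If $n=1$ then $Z$ is smooth by Lemma~\ref{lem!node} below,
$\Ga$ is planar, and its blowup is terminal.) By inversion of adjunction
$(Z,S)$ is plt. It is canonical because $K_Z+S$ is Cartier.

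Choose the coordinate $u$ so that it vanishes on no component of $\Ga$, and
lift it to $Z$. On the minimal resolution $\wS$ we have
$\dv u=E_0+\dots+E_n$, where $E_1,\dots,E_{n-1}$ are exceptional and
$\ord_{E_i}x=i$. A {\em curvette at $c$} is the image in $S$ of a smooth germ
that meets $\dv u$ transversally at a point of $E_c$, where $0<c<n$.

A {\em crepant divisor} is a divisor over $Z$ with centre $o$ and discrepancy
$0$ for $(Z,S)$. A {\em model} is a projective bimeromorphic morphism $X\to Z$
from a normal 3-fold such that:
\begin{itemize}
\item over $Z\setminus o$ it blows up a union of components of $\Ga$;
\item every divisor of $X$ over $o$ is crepant;
\item the strict transform $D$ of $S$ is $\Q$-Cartier.
\end{itemize}
On a model $K_X+D\sim0$, the pair $(X,D)$ is plt and canonical, $D\to S$ is a
crepant partial resolution, and
\begin{equation}\label{eq!disc}
a(F;X)=\ord_FD\quad\hbox{for every crepant divisor $F$.}
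\end{equation}
A model is {\em thin} if its fibre over $o$ has dimension $\le1$.

Replacing $\varepsilon S$ by $\varepsilon S'$, for a general $S'\sim S$
through $\Ga$, makes the pair klt. Thus by \cite{F} there is a model
extracting exactly the divisors over $\Ga$, every model is of Fano type over
$Z$, and we have two thin models
\[
X^+=\Proj\bigoplus_{j\ge0}\Oh_Z(jK_Z)\quad\hbox{and}\quad
X^-=\Proj\bigoplus_{j\ge0}I_\Ga^{(j)}(jS).
\]
Here $I_\Ga^{(j)}(jS)$ is the reflexive sheaf $\Oh_Z(jS)$ with the condition
of vanishing to order $j$ at the generic points of $\Ga$. The model $X^+$ is
small over $Z$ and has $-D$ ample. The model $X^-$ extracts all of $\Ga$ and
has $D$ ample.

\begin{lem}\label{lem!models}
(i) A thin model is terminal if and only if $a(F;X)>0$ for every crepant
divisor $F$. In particular $X^+$ is terminal.

(ii) The neighbourhoods of Type~A are exactly the models $X^-\to Z$ that are
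terminal. The small ones are those with $\Ga=\emptyset$, and their flip is
$X^+$.
\end{lem}

\begin{pf}
(i) A model is smooth away from the central fibre, and
$0\le a(F;X,D)\le a(F;X)$. This gives the criterion. The central fibre of
$X^+$ lies in $D$, so \eqref{eq!disc} is positive.

(ii) Let $f\colon X\to Z$ be of Type~A. Since $R^1f_*\Oh(K_X)=0$, the map
$\Oh_Z\to f_*\Oh_D$ is onto. So $S=f(D)$ is normal, and $K_Z+S\sim0$. Away
from the central fibre $X$ is smooth, so there $f$ is the blowup of a smooth
curve $\Ga$ in a smooth 3-fold \cite{M82}. As $D$ is positive on the fibres,
$\Ga\subset S$. As $D$ is ample, $X=X^-$. The converse is clear.
\end{pf}

\subsection{Nodes, partitions and paths}\label{ss!path}

On any model, $u=0$ cuts out on $D$ a reduced chain of curves from $E_0$ to
$E_n$. We call its double points {\em nodes}. The curves $E_i$ that meet the
fibre of $\wS\to D$ over a node fill an interval $i_0\le i\le i_0+n_P$. The
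node is then an $A_{n_P-1}$ point of $D$, of {\em length} $n_P$.

\begin{lem}\label{lem!node}
A terminal model is smooth along $D$ outside the nodes. At a node it has the
form
\begin{equation}\label{eq!node}
\bigl(\xi\eta=g(\zeta^m,u)\bigr)\subset\C^4_{\xi,\eta,\zeta,u}/
\tfrac1m(1,-1,a,0),\qquad D=(\zeta=0),
\end{equation}
with $a$ prime to $m$, $g(0,u)=u^\al$ and $n_P=m\al$. On $D$ we have
$\xi^m=x/u^{i_0}$.
\end{lem}

\begin{pf}
Let $m$ be the index of $D$ at a point of $D$, and take the index one cover.
It is \'etale off the point. The preimage of $D$ is a Cartier divisor
$\zeta=0$, normal because the pair is plt, and the weight $a$ of $\zeta$ is
prime to $m$. This preimage is a connected cover of degree $m$ of the
punctured germ of $D$. At a smooth point of $D$ this forces $m=1$, and $X$ is
smooth. At a node the preimage is $\xi\eta=u^\al$, with weights $(1,-1,0)$.
The cover of $X$ is Cohen--Macaulay, so it is a hypersurface with an invariant
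equation $\xi\eta-u^\al+\zeta(\cdots)$. Now apply the equivariant Morse lemma
with parameters $\zeta,u$.
\end{pf}

Let $w_k$ be the weight of $g(T,u)$ when $\wt T=k$ and $\wt u=1$, and set
$w_0=0$. The differences $w_k-w_{k-1}$ are nonincreasing and have sum $\al$.
So there is a unique {\em partition} $\la=(\la_1,\la_2,\dots)$ of $\al$ with
\begin{equation}\label{eq!wk}
w_k=\sum_j\min(k,\la_j)\quad\hbox{for all $k\ge1$.}
\end{equation}
Lemma~\ref{lem!crep} shows that it does not depend on the coordinates.

A {\em framing} of a terminal model is a meromorphic function $h$ on $Z$ with
$\ord_Sh=1$ such that the restriction to $D$ of $B=\dv h-D$ is supported on
the chain. Framings exist, because $E_0$ generates the class group of $S$ and
meromorphic functions lift from $S$ to $Z$. Write the pullback of $B|_D$ to
$\wS$ as $\sum\De(i)E_i$, and extend $\De$ piecewise linearly to $[0,n]$. Its
graph is the {\em path} of $X$. A change of framing adds an integral affine
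function to $\De$.

At a node, $h/\zeta$ restricts to a unit times $\xi^bu^e$, with $b\equiv-a$
mod $m$. So the node contributes an edge $\al(m,b)$ between two lattice
points, and $(m,b)$ is primitive. Since $B\sim K_X$, the increase of slope at
a vertex is the degree of $K_X$ on the corresponding curve. The path of $X^+$
is thus convex, and that of $X^-$, if terminal, is concave.

\subsection{The quiver and the main theorem}

Let $\wG\subset\wS$ be the strict transform of $\Ga$. Form a list
$c_1,\dots,c_d$ in which each $i$ with $0<i<n$ occurs $\wG\cdot E_i$ times.
The {\em numerical type} of the triple is this list, together with the path of
$X^+$ and the partitions at its nodes.

The quiver $Q$ has the following vertices $p$, each with a vector
$v_p\in\Z^2$ and a dimension $\bal_p$:
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c}
\hbox{one vertex for each} & v_p & \bal_p\\ \hline
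\hbox{entry $c_j$ of the list} & (0,-1) & c_j\\
\hbox{part $\la_j$ at a node of $X^+$ with edge $\al(m,b)$} & (m,b) & \la_j
\end{array}
\]
There are $\det(v_p,v_{p'})$ arrows $p\to p'$ whenever this number is
positive. Arrows increase the slope, so $Q$ is acyclic. For a representation
$M$ of $Q$, put $v(M)=\sum(\dim M_p)v_p$. Recall that $M$ is {\em rigid} if
$\Ext^1(M,M)=0$. This holds if and only if its orbit in the representation
space is open, so a dimension vector carries at most one rigid representation.

\begin{theorem}\label{th!main}
Let $(Z,S,\Ga)$ be a triple, with quiver $Q$ and dimension vector $\bal$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $X^-$ is terminal if and only if $Q$ has a rigid representation $M$ of
dimension $\bal$.

\item In that case write $M=\bigoplus M_j^{e_j}$, with the $M_j$ distinct
indecomposables. Each $v(M_j)=(m_j,b_j)$ is primitive, with $m_j>0$. The path
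of $X^-$ consists of the vectors $e_jv(M_j)$ in order of decreasing slope. The
partition at a node consists of the $e_j$ for which $v(M_j)$ has the slope of
that node. In particular, the basket of $X^-$ has $e_j$ points
$\frac1{m_j}(1,-1,-b_j)$ for each $j$.

\item Every numerical type occurs. That is, any convex lattice path over
$[0,n]$, any partitions of the lattice lengths of its edges, and any list of
integers $0<c_j<n$ come from a triple.
\end{enumerate}
\end{theorem}

By Lemma~\ref{lem!models}, the numerical types of Type~A neighbourhoods are
therefore exactly those for which $\bal$ is rigid. Parts (i) and (ii) follow
at once from Propositions~\ref{prop!split} and~\ref{prop!def}. Part (iii) is
proved in~\ref{ss!exist}.

\section{Counting crepant divisors}\label{s!crep}

\begin{lem}\label{lem!crep}
Let $X$ be a terminal model. The crepant divisors that do not lie on $X$ are
as follows.
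\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item For each compact curve of the chain and each integer $k\ge1$, one
divisor centred on that curve, with $a(F;X)=k$.

\item At a node \eqref{eq!node}, the monomial valuations
\[
\wt(\xi,\eta,\zeta,u)=\Bigl(\frac im,\ w_k-\frac im,\ \frac km,\ 1\Bigr),
\]
where $k\ge1$, $0<i<mw_k$ and $k\equiv ai$ mod $m$. These have $a(F;X)=k/m$.
\end{enumerate}
Thus the number centred at a node with discrepancy $k/m$ is $w_k$ if
$m\nmid k$, and $w_k-1$ if $m\mid k$.
\end{lem}

\begin{pf}
By \eqref{eq!disc} and terminality, the centre of $F$ lies in $D$, hence in
the chain. Put $H=\dv u$. The log discrepancy of $F$ for $(X,D+H)$ is
$1-\ord_Fu\le0$.

At a node, $K_X+D+H$ is generated by
$\frac{d\xi}\xi\wedge\frac{d\zeta}\zeta\wedge\frac{du}u$. Also $X$ is an open
subset of a modification of the toric variety $\C^3_{\xi,\zeta,u}/\bmu_m$. So
log discrepancies for $(X,D+H)$ equal those for the toric pair. They are
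$\ge0$, and vanish exactly for toric valuations. Hence $F$ is crepant if and
only if it is toric and $\ord_Fu=1$. Its weights on $\xi,\zeta,u$ are then
$(i/m,k/m,1)$ with $k\equiv ai$. Its centre is the node if and only if
$\xi$, $\zeta$ and $\eta=g/\xi$ have positive weight. This gives (b).

At the other points of the chain $D+H$ has normal crossings, and the same
argument gives the weights $(k,1)$ of (a).
\end{pf}

Let $X$ be a thin terminal model with framing $h$. Set
\[
I(X)=2\int_0^n\De+\sum\la_j^2,
\]
where the sum runs over all parts at all nodes. Let $X'$ be a second thin
terminal model. If it extracts the same components of $\Ga$, we give it the
same framing, and put $c=0$.

Suppose instead that $X'$ extracts one further component, a curvette at $c$.
On $\wS$ this curvette is cut out, together with $\sum\min(i,c)E_i$, by a
function $\varphi=x+\gamma(u)u^c$ with $\gamma(0)\ne0$. We lift $\varphi$ to
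$Z$ and frame $X'$ by $hu^c/\varphi$. In either case
\begin{equation}\label{eq!shear}
\De'(i)=\De(i)+\max(c-i,0)
\end{equation}
whenever $X$ and $X'$ agree near the generic point of the image of $E_i$. In
particular this holds for $i=0$ and $i=n$.

\begin{lem}\label{lem!count}
$I(X')=I(X)+c^2$.
\end{lem}

\begin{pf}
Let $N(K)$ be the number of crepant divisors with $\ord_Fh\le K$. It does not
depend on a model. We compute it for $K\gg0$, first on $X$.

Give a divisor of type (a) the position $l$ of its curve $E_l$, and a divisor
of type (b) the position $l=i_0+i$. Send $F$ to the point
$(l,\De(l)+a(F;X))$. By Lemma~\ref{lem!crep} and $b\equiv-a$, this is an
injection into the set of lattice points with $0<l<n$ strictly above the path.
Over each node it misses
\[
\sum_{k\ge1}(\al-w_k)=\sum_j\binom{\la_j}2
\]
of these points, and it misses no others. For $k\gg0$ the weight of $h/\zeta$
is that of its restriction to $\zeta=0$, namely $\De(l)$. So the second
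coordinate equals $\ord_Fh$ for all but finitely many $F$. The path has
lattice length $\sum\la_j$, and Pick's formula gives
\[
N(K)=\kappa-\tfrac12I(X)+\tfrac12\bigl(\De(0)+\De(n)\bigr),
\]
where $\kappa$ depends only on $K$ and $n$.

Now count on $X'$. For almost all $F$ at position $l$, the order of the new
framing exceeds $\ord_Fh$ by $\max(c-l,0)$. This adds $\binom c2$ points to
the count, so by \eqref{eq!shear}
\[
N(K)=\kappa-\tfrac12I(X')+\tfrac12\bigl(\De(0)+c+\De(n)\bigr)+\tbinom c2 .
\]
Comparing the two expressions proves the lemma.
\end{pf}

\section{Quivers with two vertices}\label{s!two}

A node is {\em simple} if it has the form \eqref{eq!node} with equation
$\xi\eta=\zeta^m+u^\al$. Its partition is $(\al)$. This section treats two
kinds of triple.

\step{Case F} $\Ga=\emptyset$, and $X^+$ has two simple nodes $P_1,P_2$ joined
by a curve $C$. The edges are $\al_1v_1$ and $\al_2v_2$, with
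$v_i=(m_i,b_i)$.

\step{Case E} $X^+=Z$ has one simple node, with edge $\al_2v_2$, and $\Ga$ is
a curvette at $\al_1$, so that $0<\al_1<m_2\al_2$. We put $v_1=(0,-1)$ and
$m_1=0$.

\medskip
In both cases $Q$ is the Kronecker quiver with $\de=\det(v_1,v_2)>0$ arrows.
In Case~F we have $\de=m_1m_2K\cdot C$, and in Case~E we have $\de=m_2$. Put
\[
\chi=\al_1^2-\de\al_1\al_2+\al_2^2 .
\]

Suppose that $\chi>0$ and $\al_1\le\al_2$. Define sequences by
$\rho_{i+1}=\de\rho_i-\rho_{i-1}$ and $\ell_{i+1}=\de\ell_i-\ell_{i-1}$,
starting from
\[
\rho_{-1}=(-1,0),\quad\rho_0=(0,1),\qquad\ell_{-1}=\al_2,\quad\ell_0=\al_1 .
\]
Since $\ell_{i+1}\ell_{i-1}=\ell_i^2-\chi$, the $\ell_i$ decrease while they
are positive. So there is a first $j\ge0$ with $\ell_{j+1}\le0$. With
$\be_1=-\ell_{j+1}\ge0$ and $\be_2=\ell_j>0$ we have
\begin{equation}\label{eq!beta}
(\al_1,\al_2)=\be_1\rho_j+\be_2\rho_{j+1},\qquad\be_1+\be_2<\al_1+\al_2 .
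\end{equation}
The vectors $\rho_j,\rho_{j+1}$ are the dimensions of consecutive
preprojective representations $N_1,N_2$. They form an exceptional pair, and
$N_1^{\be_1}\oplus N_2^{\be_2}$ is rigid. If $\al_1>\al_2$, the mirror image
of this construction gives an exceptional pair $N_1,N_2$ of preinjectives with
the same properties.

\begin{prop}\label{prop!two}
If $\chi\le0$ then $X^-$ is not terminal. If $\chi>0$ then $X^-$ is terminal
with simple nodes. These have partitions $(\be_1),(\be_2)$ and edges
$\be_1v(N_1),\be_2v(N_2)$, in that order, where a term with $\be_i=0$ is
omitted.
\end{prop}

\begin{pf}
Suppose that $X^-$ is terminal. Its path is concave, so it lies on or above
the chord $\al_1v_1+\al_2v_2$. The vectors $\al_1v_1$, $\al_2v_2$ and the
chord bound a triangle of area $\de\al_1\al_2/2$ below the chord. In both
cases Lemma~\ref{lem!count} therefore reads
\[
\chi=\sum\la_j^2+2\cdot(\hbox{area between the path of $X^-$ and the chord})>0,
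\]
with the sum over the parts of $X^-$. From now on assume $\chi>0$.

\step{Step 1. Equations}
Let $W\subset\C^6_{x_0,\dots,x_3,z,u}$ be given by
\begin{equation}\label{eq!W}
x_0x_2=z^{m_2}x_1^\de+u^{\al_2},\qquad x_1x_3=z^{m_1}x_2^\de+u^{\al_1},
\end{equation}
and let $W^\circ=W\setminus(x_1=x_2=0)$. Let $\widehat G$ be the group of all
rescalings of the $x_i$ and $z$ that preserve \eqref{eq!W}. We find a subgroup
$G\subset\widehat G$ of index $\de$ with two properties.
\begin{itemize}
\item $G$ acts freely where $zu\ne0$, and at the general point of $z=0$ in
$W^\circ$.
\item The algebra defining $X^-$ is, over the germ $Z$, the algebra of
functions on $W^\circ$ that transform under $G$ as a power $z^k$ with $k\ge0$.
\end{itemize}

In Case~E, rescale $\xi,\eta$ by units in $u$ so that $\Ga$ is
$\zeta=\xi^{m_2}+u^{\al_1}=0$. Put $(\xi,\eta,\zeta)=(x_2,x_0,zx_1)$ and
$G=\C^*\times\bmu_{m_2}$, where $\C^*$ has weights $1,-1,1$ on $z,x_1,x_3$.
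Then $(x_1\ne0)/G$ has germ $Z$, and $x_1=0$ is the divisor over $\Ga$. Both
properties follow.

In Case~F we show that $X^+\cong W^\circ/G$ near $C$. Let $B_i$ be the divisor
at $P_i$ defined by whichever of $\xi,\eta$ is nonzero along $C$. It is closed
near $C$, and $B_i\cdot C=1/m_i$. Since $H^1(\Oh)=0$, line bundles on $X^+$
are determined by their degree on $C$. A combination of $D,B_1,B_2$ that is
Cartier at $P_1$ becomes Cartier on subtracting a multiple of $B_2$. Hence it
is linearly equivalent to a multiple of $B_2$. In particular there are
functions $f_1,f_2$ with
\[
\dv f_1=m_1D+\de B_2\quad\hbox{and}\quad\dv f_2=m_2D+\de B_1 .
\]

We claim that $H^1(\Oh(-B_1))=0$. For $k\ge0$ put $\Theta=-B_1-kD$, and form
restrictions on the index one covers. Then $\Theta\cdot C\ge-1/m_1$, and
rounding down at the two nodes leaves a line bundle of degree $>-2$ on $C$.
The end curves of the chain are Stein, so $\Oh(\Theta)$ has no $H^1$ on the
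chain $D\cap(u=0)$. By Nakayama's lemma it has no $H^1$ on $D$. Thus
$H^1(\Theta-D)\to H^1(\Theta)$ is onto. As $-D$ is ample, Serre vanishing
proves the claim. The same holds for $B_2$.

So units on $B_i$ extend to $X^+$. On $B_i$ we have $\zeta^{m_i}=-u^{\al_i}$,
and $f_i$ is a unit times $\zeta^{m_i}$. We may therefore assume that
$f_i+u^{\al_i}$ vanishes on $B_i$.

Let $\Lambda\subset\Z D\oplus\Z B_1\oplus\Z B_2=\Z^3$ be the lattice of
principal divisors, and put $G=\Hom(\Z^3/\Lambda,\C^*)$. Units on $Z$ have
roots, so the choice of $f_1,f_2$ extends to a multiplicative choice of
equations for the elements of $\Lambda$. This gives homogeneous coordinates
$z,x_1,x_2$ for $D,B_1,B_2$, with $f_1=z^{m_1}x_2^\de$ and
$f_2=z^{m_2}x_1^\de$. Define $x_3,x_0$ by \eqref{eq!W}.

The stabiliser of $x_2$ is $\bmu_{m_1}$ in $G$ and has order $m_1\de$ in
$\widehat G$. So $G$ has index $\de$. Near $P_1$, let $\xi$ be the coordinate
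along $C$. Then $f_1=(1+\xi e)\zeta^{m_1}$ for some function $e$, and
$x_1,x_3,z$ are unit multiples of $\xi,\ \eta+e\zeta^{m_1},\ \zeta$. Hence
$X^+\to W^\circ/G$ is a local isomorphism at $P_1$, and likewise at $P_2$. It
is one along the rest of $C$ because $x_1^{m_1}/x_2^{m_2}$ has degree $1$ on
$C$. Finally, $x_1,x_2$ are the only variables of positive degree on $C$. So
$W^\circ/G$ is projective over the affine quotient of $W$, with fibre $C$ over
the origin. Both properties follow.

In both cases $x_2x_3\ne0$ at the general point of $E_0$, and $x_0x_1\ne0$ at
that of $E_n$. Using the symmetry $x_i\leftrightarrow x_{3-i}$, we now assume
$\al_1\le\al_2$, and allow either $m_1$ or $m_2$ to vanish.

\step{Step 2. Division}
Write \eqref{eq!W} as $x_{i-1}x_{i+1}=p_ix_i^\de+q_i$ for $i=1,2$. Continue
these relations to $i\ge3$, with coprime monomials $p_i,q_i$ in $z,u$
determined by
\[
q_{i+2}/p_{i+2}=p_iq_{i+1}^\de/q_i .
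\]
Let $W_i$ be defined by relations $i$ and $i+1$, and let
$W_i^\circ=W_i\setminus(x_i=x_{i+1}=0)$. The groups $G\subset\widehat G$ act
on every $W_i$, and $\widehat G$ is again the group of all rescalings.

We claim that $W_i^\circ$ and $W_{i+1}^\circ$ are isomorphic in codimension
$1$, and isomorphic where $zu\ne0$. Modulo $x_{i+1}$ we have
\[
x_{i+2}^\de(p_ix_i^\de+q_i)\equiv q_ix_{i+2}^\de+p_iq_{i+1}^\de .
\]
So where $zu\ne0$, the new variable $x_{i+3}$ is a polynomial in
$x_{i-1},\dots,x_{i+2}$. In the same way $x_{i-1}$ is a polynomial in
$x_i,\dots,x_{i+3}$. Since each pair $p_i,q_i$ is coprime, the divisors $z=0$
and $u=0$ of $W_i^\circ$ are irreducible, and have $x_ix_{i+1}x_{i+2}\ne0$ at
their general points. The same holds on $W_{i+1}^\circ$, so these divisors
correspond. This proves the claim.

Let $\mu_i$ be the pairing of $\rho_i$ with $(m_1,m_2)$. Induction gives
\[
q_{i+3}/p_{i+3}=z^{\mu_i}u^{\ell_{i+1}}\quad(-1\le i\le j),\qquad
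q_{j+4}/p_{j+4}=z^{\mu_{j+1}}u^{-\ell_j}.
\]
Put $\mu=\mu_j$ and $\mu'=\mu_{j+1}$. Both are positive: if $m_2=0$ then
$\al_2<\de\al_1$, so $j\ge1$. With
$(y_0,\dots,y_3)=(x_{j+2},\dots,x_{j+5})$, the variety $W_{j+3}$ is
\begin{equation}\label{eq!Wminus}
y_0y_2=u^{\be_1}y_1^\de+z^{\mu},\qquad y_1y_3=u^{\be_2}y_2^\de+z^{\mu'} .
\end{equation}

\step{Step 3. The model}
By Step~2, the normal varieties $W^\circ$ and $W_{j+3}^\circ$ have the same
functions. Now $y_1^\de$ and $y_2^\de$ transform as $z^\mu$ and $z^{\mu'}$.
The two affine charts of the $\Proj$ that they define make up
$X'=W_{j+3}^\circ/G$. So $X'$ is an open subset of $X^-$. By
\eqref{eq!Wminus}, its complement lies in $D=(z=0)$.

The chart $y_1\ne0$ is the quotient of $y_0y_2=z^\mu+u^{\be_1}$ by the
stabiliser $G_1\subset G$ of $y_1$. The stabiliser in $\widehat G$ has order
$\mu\de$, so $G_1$ has order $\mu$. An element of $G_1$ that fixes $z$ fixes
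the curve $y_0=y_2=0$, on which $zu\ne0$ in general. An element that fixes
$y_2$ fixes the divisor $z=0$. By Step~1 both elements are trivial. So $G_1$
acts on $y_0,y_2,z$ as $\frac1\mu(1,-1,a)$ with $a$ prime to $\mu$. The chart
is thus terminal. It has a simple node of length $\mu\be_1$ if $\be_1>0$, and
no node otherwise. Similarly, the chart $y_2\ne0$ is terminal with a simple
node of length $\mu'\be_2$.

If there are two nodes, they are joined by the compact curve
$C'=(y_0=y_3=z=u=0)$. By \eqref{eq!beta} the lengths add up to
$m_1\al_1+m_2\al_2=n$. Since $o$ is the only singular point of $S$, it follows
that $X'$ contains the whole fibre of $D$ over $o$. Hence $X'=X^-$ over the
germ $Z$.

It remains to find the path. Its total vector is $\al_1v_1+\al_2v_2$, which
settles the case $\be_1=0$. Suppose that $\be_1>0$. On $E_0$ we have
$x_2x_3\ne0$, and $p_i=1$, $q_i=0$ for $3\le i\le j+2$. So $y_0y_1\ne0$ on
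$E_0$, and the node of index $\mu$ comes first. The divisor $y_1=0$ has degree
$1/\mu'$ on $C'$, so $K\cdot C'=-\de/\mu\mu'$. The total vector, the two
lengths and this change of slope determine the two edges. The vectors
$\be_1v(N_1),\be_2v(N_2)$ satisfy the same conditions, because
$\det(\rho_j,\rho_{j+1})=-1$.
\end{pf}

\section{Split triples}\label{s!split}

A node is {\em split} if $g$ is a unit times $\prod_j(T+r_j(u))$, with
$\ord r_j=\la_j$. A triple is {\em split} if all nodes of $X^+$ are split and
$\wG$ is a disjoint union of curvettes.

\begin{prop}\label{prop!split}
Theorem~\ref{th!main}, (i) and (ii) hold for split triples.
\end{prop}

\subsection{Exceptional sequences}

A sequence $M_1,\dots,M_r$ of rigid indecomposable representations of $Q$ is
{\em exceptional} if $\Hom(M_j,M_i)=\Ext^1(M_j,M_i)=0$ for $j>i$. We use two
standard facts \cite{CB,Ri}. For $i<j$, at most one of $\Hom(M_i,M_j)$ and
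$\Ext^1(M_i,M_j)$ is nonzero. If the first is zero, the extension closure of
$M_i,M_j$ is an exact abelian subcategory, equivalent to the representations
of the Kronecker quiver with $\dim\Ext^1(M_i,M_j)$ arrows.

By the definition of $Q$, the antisymmetrised Euler form is $-\det(v,v')$.
Hence for $i<j$
\begin{equation}\label{eq!ext}
\dim\Ext^1(M_i,M_j)=\max\bigl(\det(v(M_i),v(M_j)),\,0\bigr).
\end{equation}

A {\em state} is an exceptional sequence with integers $e_i>0$ such that
$\sum e_i\dim M_i=\bal$, and with the following property:
\begin{quote}
$(*)$ if a rigid representation $M$ of dimension $\bal$ exists, it has a
filtration with successive quotients $M_1^{e_1},\dots,M_r^{e_r}$, read from
the top.
\end{quote}
The simple representations in order of increasing slope, with those of vector
$(0,-1)$ first, form a state.

\begin{lem}\label{lem!move}
In a state, suppose that $\de=\det(v(M_i),v(M_{i+1}))>0$, and put
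$\chi=e_i^2-\de e_ie_{i+1}+e_{i+1}^2$. If $\chi\le0$ then $\bal$ carries no
rigid representation. If $\chi>0$ we get a new state on replacing
$M_i^{e_i},M_{i+1}^{e_{i+1}}$ by the terms $N_1^{\be_1},N_2^{\be_2}$ of
Section~\ref{s!two}, formed in the extension closure of $M_i,M_{i+1}$.
\end{lem}

\begin{pf}
Suppose that $M$ is rigid, and that $M'\subset M$ satisfies
$\Hom(M',M/M')=0$. Since $\Ext^2=0$, we have
$\Ext^1(M',M)=\Ext^1(M,M/M')=0$. The long exact sequences then show that $M'$
and $M/M'$ are rigid.

Apply this twice to the filtration $(*)$. The subquotient $N$ made of
$M_i^{e_i}$ and $M_{i+1}^{e_{i+1}}$ is rigid, so $\chi=\dim\End N>0$. By
uniqueness, $N\cong N_1^{\be_1}\oplus N_2^{\be_2}$, which gives $(*)$ for the
new sequence. Whether or not $M$ exists, the new sequence is exceptional when
$\chi>0$, since $N_1,N_2$ lie in the extension closure of $M_i,M_{i+1}$.
\end{pf}

\subsection{Proof of Proposition~\ref{prop!split}}

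We say that a thin terminal model with simple nodes {\em matches} a state if
two conditions hold. The state begins with the simple representations of the
curvettes not yet extracted, with multiplicities $c_j$. Its remaining terms
correspond in order to the nodes, with edges $e_iv(M_i)$ and partitions
$(e_i)$.

At a split node of $X^+$, write $g=g_1g_2$ and blow up $(\xi,g_1)$ on the
index one cover. This is small and crepant, with charts $\xi\eta'=g_1$ and
$\xi'\eta=g_2$ modulo $\bmu_m$. Repeating gives a model with one simple node
for each part, and with the same path. It matches the initial state. We now
change the model and the state together.

\step{Extracting a curvette}
Let $R$ be the last remaining simple representation of vector $(0,-1)$, and
let its curvette be at $c$. Write $c'$ for the multiplicity of $R$, so that
$c'=c$ to begin with. Let $M_i^{e_i}$ be the next term, with $v(M_i)=(m,b)$.

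If $c'\ge me_i$, the move of Lemma~\ref{lem!move} replaces $R^{c'},M_i^{e_i}$
by $N^{e_i},R^{c'-me_i}$, where $v(N)=(m,b-m)$. This is the change
\eqref{eq!shear} on an edge lying to the left of $c$. Repeat until one of two
things happens.

If $c'$ becomes $0$, the curvette meets the chain at a smooth point. We blow
it up, and the result matches the state by \eqref{eq!shear}.

If $0<c'<me_i$, the curvette passes through the node of $M_i$, and the germ
there is in Case~E. We replace this germ by its model $X^-$, and blow up the
curvette elsewhere. If $\chi>0$, Proposition~\ref{prop!two} and
\eqref{eq!shear} show that the result matches the next state.

\step{Antiflipping a curve}
Once all curvettes are extracted, suppose that a curve $C$ of the chain has
$K\cdot C>0$. The central fibre is a curve, so a sum of general divisors
transverse to its other components is free and contracts $C$. This contraction
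is small, because the fibres over $\Ga\setminus o$ are $K$-negative. Its germ
is in Case~F, and we replace it by its model $X^-$. If $\chi>0$, the result
again matches the next state. By \eqref{eq!beta} the sum $\sum e_i$ drops, so
there are only finitely many such steps.

\step{Failure}
Suppose that some step has $\chi\le0$. Then $\bal$ is not rigid, by
Lemma~\ref{lem!move}. By Proposition~\ref{prop!two}, the step produces a thin
model $X'$ and a crepant divisor $F$ with $a(F;X')=0$.

Take $k$ with $kD$ free on $X^-$, and a general $\psi\in H^0(X^-,kD)$. By
\eqref{eq!disc}, $\ord_F\psi=-k\,a(F;X^-)$. Every divisor of $X'$ lies on
$X^-$, so $\psi$ is also a section of $kD$ on $X'$, and $\ord_F\psi\ge0$.
Hence $a(F;X^-)=0$, and $X^-$ is not terminal.

\step{Success}
Otherwise we reach a terminal model $X$ that extracts all of $\Ga$ and has a
concave path. The slopes of the $v(M_i)$ are nonincreasing, so
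$\bigoplus M_i^{e_i}$ is rigid by \eqref{eq!ext}.

The divisor $D$ is nef on the curves of the chain, and automatically on the
curves not contained in it. So it defines a small crepant morphism $X\to X^-$.
Thus $X^-$ is terminal, with the same path. Consecutive nodes of equal slope
merge into one node of $X^-$. The crepant divisors centred there are those
centred at the old nodes and on the curves between them. By
Lemma~\ref{lem!crep}, the numbers $w_k$ therefore add. By \eqref{eq!wk}, the
new partition consists of the corresponding $e_i$. \hfill Q.E.D.

\section{Deforming to a split triple}\label{s!def}

Terminality is not in general a closed condition, so the passage from split
triples to all triples needs an argument. We use two results of Koll\'ar and
Mori on flat deformations over a germ.
\begin{itemize}
\item A proper morphism with $f_*\Oh=\Oh$ and $R^1f_*\Oh=0$ extends to any
deformation of its source (\cite{KM92}, 11.4).
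\item The flop of a terminal 3-fold extends to any deformation, and commutes
with base change (\cite{KM92}, 11.10).
\end{itemize}

\begin{prop}\label{prop!def}
For every triple there is a split triple of the same numerical type with the
following property. If either of the two models $X^-$ is terminal, then so is
the other, and they have the same path and partitions.
\end{prop}

\begin{pf}
We construct a family of triples over a small disc $U\ni t$, and show that the
discrepancies on $X_t^-$ are constant.

\step{Step 1. The family}
At a node of $X^+$, all monomials of $g$ lie in the Newton polygon of
$\prod(T+u^{\la_j})$, by \eqref{eq!wk}. Put $g_t=g+tg'$, where $g'$ is a
general combination of the monomials on the compact edges of that polygon,
other than $u^\al$. The numbers $w_k(g_t)$ are constant. For $t\ne0$ the edges
have integral slopes and their polynomials have simple roots, so $g_t$ is
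split.

Off the node, $\xi,\zeta,u$ are coordinates along the $\xi$-axis of the cover
for every $t$, and similarly for the $\eta$-axis. So these local families glue
to the product family along the rest of the chain. We get a deformation
$X_t^+$ of $X^+$ in which $D$ and the path are constant. It blows down to a
deformation $Z_t\supset S$ of $Z$, and $X_t^+$ is the canonical model of
$Z_t$.

Line bundles on $\wS$ are determined by their degrees on the exceptional
curves. So $\wG$ is linearly equivalent to a disjoint union of curvettes at
$c_1,\dots,c_d$. Let $\wG_t$ be the pencil that these two curves span, with
$\wG_0=\wG$. For small $t\ne0$ the triple $(Z_t,S,\Ga_t)$ is split, and has
the given numerical type.

\step{Step 2. A family of terminal models}
We first resolve $D$. At a node where the 3-fold is singular, blow up the
family with weights from Lemma~\ref{lem!crep}(b) for $k=1$ (compare
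\cite{Ha}). On each fibre the four charts are the terminal quotient
singularities $\frac1i(m,-m,-1)$ and $\frac1{mw_1-i}(m,-m,-1)$, together with
\[
\bigl(\xi\eta=g_t(u\zeta^m,u)/u^{w_1}\bigr)/\bmu_m
\quad\hbox{and}\quad
\bigl(\xi\eta=g_t(\zeta,\zeta u)/\zeta^{w_1}\bigr).
\]
The last chart misses $D$ and has isolated $cA$ points. So the fibres are
terminal models. Their new nodes are shorter, and again have $w_k$ independent
of $t$. The exceptional divisor has reduced irreducible fibres, given by the
leading form of $\xi\eta=g_t$. At a node where the 3-fold is smooth and $D$ is
singular, use the ordinary blowup. After finitely many steps $D=\wS$, and it
lies in the smooth locus.

Next blow up the family of curves $\wG_t$. Each is a reduced Cartier divisor
in $D$, so this creates only isolated $cA$ points, away from $D$. Finally,
blow up the curves $E_i\times U\subset D\times U$ repeatedly, until the map
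from the central fibre to $X_0^-$ is a morphism at the generic point of every
$E_i$. Finitely many blowups suffice, by elimination of indeterminacy in a
2-dimensional regular local ring.

We obtain a family of terminal models $Y_t$, smooth along $D=\wS$. Their
divisors over $o$ form $\Q$-Cartier families $F_{j,t}$, proper over $U$. These
families have reduced irreducible fibres: one cannot contain a fibre of
another, because $u$ vanishes to order exactly $1$ along each crepant divisor.
By Lemma~\ref{lem!crep}, all other crepant divisors of $Z_t$ are those of type
(a) over the $E_i$.

Put $a_j=a(F_{j,0};X_0^-)$ and
\[
L_t=D+\sum a_jF_{j,t}.
\]
Then $L_0$ is the pushforward of the pullback of the ample divisor $D$ on
$X_0^-$. So $L_0$ is movable and has ample model $X_0^-$. By the last series
of blowups, $L_0|_D$ is the pullback of an ample divisor, and so is nef.

\step{Step 3. Only flops occur}
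Run the $L_0$-MMP on $Y_0$ over $Z_0$. Every step is small, because $L_0$ is
movable. We claim that every step is a flop disjoint from $D$.

No contracted curve lies in $D$, because $L_0|_D$ is nef. So $D$ has degree
$\ge0$ on the extremal ray, and is finite over its image. Suppose that the
degree is positive. After the flip, the transform $D'$ is negative on the
flipped curves, so it contains them. But $D'$ is a crepant partial resolution
of $S$, so it is dominated by $D=\wS$. It is then also finite over its image,
a contradiction. Hence the degree is zero. The contracted curves are therefore
$K$-trivial and miss $D$, as claimed.

Each flop extends to the family. So we may assume that $L_0$ is nef. It is
then the pullback of $D$ by a morphism $Y_0\to X_0^-$.

\step{Step 4. Conclusion}
A large multiple of $L_0$ is free and has $H^1=0$. Its sections extend, so
$L_t$ is semiample for small $t$. The morphism $Y_0\to X_0^-$ contracts every
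$F_{j,0}$, so
\[
L_t^2\cdot F_{j,t}=L_0^2\cdot F_{j,0}=0 .
\]
Thus $L_t$ contracts every $F_{j,t}$. It has degree $1$ on the general fibres
over $\Ga_t$, and so does not contract those divisors. Its ample model is
therefore $X_t^-$, and $L_t$ is the pullback of $D$. By \eqref{eq!disc},
$a(F;X_t^-)=\ord_FL_t$ for every crepant divisor $F$, and this is independent
of $t$. By Lemma~\ref{lem!models}, so is the terminality of $X_t^-$.

Suppose that the $X_t^-$ are terminal. The path of $Y_t$ is constant, since it
is determined by the degrees of $D$ on the $E_i$. The path of $X_t^-$ is
obtained from it by subtracting the coefficients of $\sum a_jF_{j,t}|_D$, so
it is constant too. The centres of a family of crepant divisors sweep out an
irreducible set. Each centre is a node or a curve of the chain, so it does not
vary with $t$. By Lemma~\ref{lem!crep}, the partitions are constant.
\end{pf}

\section{Existence and applications}\label{s!app}

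\subsection{Proof of Theorem~\ref{th!main}, (iii)}\label{ss!exist}

Let the convex path have edges $\al_i(m_i,b_i)$. For each edge take a chart
\eqref{eq!node} with $a=-b_i$ and $g=\prod_j(T+\gamma_ju^{\la_j})$. Here the
constants $\gamma_j$ are distinct and have product $1$. Glue consecutive
charts by
\[
\eta_i^{m_i}=\xi_{i+1}^{-m_{i+1}},\qquad
\zeta_i\eta_i^{-b_i}=\zeta_{i+1}\xi_{i+1}^{b_{i+1}},\qquad u=u,
\]
and let $X$ be the germ along the resulting chain of compact curves
$C=\sum C_i$. It is terminal, and $K_X+D\sim0$. The degrees $K_X\cdot C_i$ are
the changes of slope, so they are positive.

The surface $H=(u=0)$ is toric, and $-K_H$ is $C$ plus the two end curves. So
$C\cdot C_i<0$ on $H$ for every $i$, and $C$ contracts to a cyclic quotient
singularity. By \cite{KM92}, 11.4, this extends to a contraction $X\to Z$. It
is small, since the contracted curves are $D$-negative and so lie in $C$. The
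image $S$ of $D$ is normal because $R^1\Oh(K_X)=0$, and it is of type
$A_{n-1}$. Thus $X=X^+$. For $\Ga$, take general curvettes at
$c_1,\dots,c_d$. \hfill Q.E.D.

\subsection{Extractions from curves}

Let $Z$ be smooth, and let $\Ga$ be a reduced curve on an $A_{n-1}$ surface
$S\subset Z$. The length $d$ of the list $c_1,\dots,c_d$ is the multiplicity
of $\Ga$. A terminal extraction from $\Ga$, if there is one, is the symbolic
blowup $X^-$ (\cite{Tz}, Proposition~1.2).

\begin{cor}\label{cor!gr}
$\Ga$ has a terminal extraction if and only if $\GL(n)$ has a dense orbit on
\[
\Gr(c_1,n)\times\dots\times\Gr(c_d,n).
\]
In that case, decompose $\C^n$ with its $d$ general subspaces into
indecomposable configurations. Each summand whose ambient space has dimension
$m$ contributes one point of index $m$ to the basket of the extraction.
\end{cor}

\begin{pf}
Here $X^+=Z$ has one node, with $m=1$ and partition $(n)$. So $Q$ is the star
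with one arrow from each of $d$ outer vertices to a central vertex, and
$\bal=(c_1,\dots,c_d;n)$. A general representation consists of $d$ injective
maps. Its orbit is open if and only if the orbit of their images is. Now apply
Theorem~\ref{th!main}.
\end{pf}

\step{Small multiplicities}
By \cite{CHZ}, Theorem~5.1, a product of at most four Grassmannians has a
dense orbit unless $d=4$ and $\sum c_j=2n$. So on an $A_{n-1}$ surface every
curve of multiplicity $\le3$ has a terminal extraction, and a curve of
multiplicity $4$ has one if and only if $\sum c_j\ne2n$. In general a dense
orbit requires $\sum c_j(n-c_j)\le n^2-1$, so that $d\le n+1$.

Three lines in $\C^2$ give a point $\frac12(1,1,1)$. This is the example of
Prokhorov and Reid, worked out in \cite{D1}. For $w<i\le n/2$, the vector
$(w,i,n-w;n)$ decomposes as
\[
w\,(1,1,1;2)+(i-w)\,(0,1,1;1)+(n-i-w)\,(0,0,1;1).
\]
So $D$ has an $A_{2w-1}$ point of index $2$, and Gorenstein points $A_{i-w-1}$
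and $A_{n-i-w-1}$. This agrees with Ducat's calculation by unprojection
\cite{D2}.

\step{Singular base}
If $Z$ is a terminal point \eqref{eq!node} of index $m$, then $Q$ is complete
bipartite, with $m$ arrows from each $c_j$ to each $\la_i$. For a cyclic
quotient point we have $\la=(1)$ and $n=m$. The Euler form of $\bal$ is then
$1-\sum c_j(m-c_j)$, which is $\le0$ if $\Ga\ne\emptyset$. So $\bal$ is not
rigid, in agreement with Kawamata's theorem that such a point lies on no curve
with a terminal extraction.

\subsection{The $\G_m$ cover of a flip}

Reid \cite{R} proposed to describe a flip through the ring
$A=\bigoplus_{j\in\Z}H^0(Z,\Oh_Z(jS))$, viewed as a deformation of its section
by the equation $z\in A_1$ of the elephant. Diptych varieties carry this out
for two toric panels built from a continued fraction $[d,e,d,\dots]$.
Theorem~\ref{th!main} determines the section for every flip of Type~A.

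\begin{cor}\label{cor!cover}
Let $X^-\to Z\leftarrow X^+$ be a flip of Type~A, with rigid representation
$M=\bigoplus M_j^{e_j}$. Let $\Pi$ be the lattice polygon whose lower boundary
consists of the $\bal_pv_p$, and whose upper boundary consists of the
$e_jv(M_j)$. Then $A/(z)$ is, over the germ $S$, the coordinate ring of the
Gorenstein toric 3-fold defined by $\Pi$. In particular $A$ is generated over
$\Oh_Z$ by $z$ and lifts of the Hilbert basis of the cone dual to $\Pi$.
\end{cor}

\begin{pf}
Use the same framing $h$ on both models. Take $X=X^-$ if $j\ge0$, and $X=X^+$
if $j<0$, so that $jD$ is nef. Kawamata--Viehweg vanishing gives
$H^1(X,(j-1)D)=0$. Hence $A_j/zA_{j-1}=H^0(D,jD|_D)$. This module is generated
by the monomials $x^pu^qh^{-j}$ with $pi+q\ge j\De(i)$ for all $i$. By
Theorem~\ref{th!main}, these correspond exactly to the integral affine
functions $(i,l)\mapsto pi+q-jl$ that are nonnegative on $\Pi$.
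\end{pf}

\end{document}
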